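\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cts}{\mathrm{cts}}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{unnumberedtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
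\newtheorem{example}[prop]{Example}
\newtheorem{conventions}[prop]{Conventions}

\title[Failure of weak chromatic splitting]{The weak chromatic splitting conjecture is false at every height above two.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The $K(n)$-local sphere is a homotopy limit of $E(n)$-localized finite spectra, and Hopkins' chromatic splitting conjecture about this limit has been a principal reason to study derived limits of comodules. The weak form of the conjecture predicts that $L_{n-1}S^\wedge_p\to L_{n-1}L_{K(n)}S$ has a retraction. It is known to be true for $n\le 2$.

We prove that it is false for every $n\ge 3$ and every prime $p$. More generally, $L_tS^\wedge_p\to L_tL_{K(n)}S$ has no retraction when $n/2<t<n$, and neither does the corresponding map into a derived limit of comodules. The obstruction is that the rational generators of degree $1-2i$ at heights $n$ and $t$ become equal in $L_0L_{K(t)}L_{K(n)}S$ as soon as $i>n-t$. We obtain this equality from a $p$-adic regulator class of Dieudonn\'e modules.
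\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

Fix a prime $p$, and let $E$ be a homology theory of Adams type. In general $E$-homology does not commute with homotopy limits. Hopkins and Sadofsky \cite{Sadofsky} proposed to calculate $E_*(\holim_j X_j)$ by a spectral sequence whose input is the derived limit $R^*\lim_j^{E_*E}E_*X_j$ in the category of $E_*E$-comodules. For mod $p$ homology, Salch \cite{Salch} identified this input, under mild hypotheses, with local cohomology of the Steenrod algebra, and pointed to the case of Hopf algebroids as the next problem.

The most prominent instance of that problem is the tower
\begin{equation}\label{tower}
\dots\to E_*/I_n^3\to E_*/I_n^2\to E_*/I_n
\end{equation}
for a Morava $E$-theory $E$ of height $n$. Its spectral sequence converges to the $E$-homology of the $K(n)$-local sphere \cite[Theorem D]{BP}. The hope, expressed in \cite{HoveyProducts} and \cite{BP}, has been that such spectral sequences would shed light on Hopkins' {\em chromatic splitting conjecture} \cite{HoveyCSC}. The {\em weak} form of that conjecture asserts that, for every finite spectrum $F$, the map
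\begin{equation}\label{iota}
\iota: L_{n-1}F^\wedge_p\to L_{n-1}L_{K(n)}F
\end{equation}
in the chromatic fracture square has a retraction. The {\em strong} form also prescribes the complementary summand.

The weak conjecture is classical for $n=1$. It is true for $n=2$ at every prime, by \cite{SY,Behrens} for $p\ge5$, by \cite{GHM} for $p=3$, and by \cite{BGH} for $p=2$. In this paper we settle it at all remaining heights and primes. The following is Theorem \ref{main thm} together with Corollary \ref{main cor}.

\begin{unnumberedtheorem}
Let $p$ be any prime, let $n/2<t<n$, and let $F$ be a finite spectrum with nonzero rational homology. Then $L_tF^\wedge_p\to L_tL_{K(n)}F$ has no retraction. Consequently the weak chromatic splitting conjecture holds at height $n$ and the prime $p$ if and only if $n\le2$.
\end{unnumberedtheorem}

The obstruction lies in rational homotopy. The Morava stabilizer group of height $h$ has a standard rational cohomology class in each degree $2i-1$, built from the reduced trace. It determines an element $\zeta_{h,i}\in\pi_{1-2i}L_0L_{K(h)}S$, which is zero for $i>h$. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} proved that $\pi_*L_0L_{K(h)}S$ is the exterior $\Q_p$-algebra on $\zeta_{h,1},\dots,\zeta_{h,h}$. Theorem \ref{relation} compares these generators at different heights:

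\begin{unnumberedtheorem}
Let $p$ be any prime, let $0<t<n$, and let $i>n-t$. Then $\zeta_{n,i}$ and $\zeta_{t,i}$ have the same image under the canonical maps
\[ \pi_{1-2i}L_0L_{K(n)}S\longrightarrow \pi_{1-2i}L_0L_{K(t)}L_{K(n)}S\longleftarrow\pi_{1-2i}L_0L_{K(t)}S.\]
\end{unnumberedtheorem}

The first theorem follows quickly from the second. A retraction must kill $\zeta_{n,i}$, since $S^\wedge_p$ has no rational homotopy in negative degrees, and it must preserve $\zeta_{t,i}$. If $n-t<i\le t$, it cannot do both.

There has been much recent work on the conjecture above height two.
\begin{itemize}
\item Counterexamples to the weak conjecture were known at primes which are small relative to the height. OpenAI \cite{OAIweak} gives them for $n=p\ge5$, and for $n=p+1$ with $p\ge7$. See also the report of Beaudry and Schlank discussed in \cite[section 5]{BMR}.
\item There is also positive evidence. Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{BMR} prove that \eqref{iota} has a retraction {\em after $K(n-1)$-localization} when $p-1\nmid n-1$. For $p>n+1$, OpenAI \cite{OAIfiltered} constructs a filtration of $L_{n-1}L_{K(n)}S$ whose layers are the predicted summands and whose first stage is $\iota$.
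\item The closest predecessor of this paper is OpenAI's disproof \cite{OAIrational} of the {\em strong} conjecture for $n=3$ and $p\ge5$. Using the Fargues--Fontaine curve, it shows that the degree three classes at heights $3$ and $2$ become proportional in an auxiliary completed theory. It deduces that $L_0L_{K(3)}S\to L_0L_{K(2)}L_{K(3)}S$ is nonzero on $\pi_{-3}$, and it leaves the weak conjecture as a separate question\footnote{For $n=3$ and $p\geq 5$, the failure of the weak conjecture can also be deduced by combining \cite{OAIrational} with the filtration of \cite{OAIfiltered}. Compare \cite{OAIoverlap}, where an attaching map of such a filtration is shown to be nonzero.}. We owe to that paper the idea of comparing the classes at two heights, and of testing a splitting with the transformation $L_0\to L_0L_{K(t)}$.
\end{itemize}
Our comparison takes place in $L_{K(t)}L_{K(n)}S$ itself, which is what an obstruction to a retraction requires. It is proved by a different method, uniformly in $n,t,i$ and $p$, and it uses no results from the papers in this list.

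The remaining results are distributed as follows.
\begin{enumerate}
\item Section \ref{sec witt} describes $p$-adic \'etale cohomology of a diagram of rings as a derived limit of Witt vectors. This lets us carry cohomology classes from perfect rings back to the imperfect rings which occur in topology.
\item Section \ref{sec regulator} constructs additive characteristic classes $\rho_i$, of degree $2i-1$, for vector bundles over Witt vectors of perfect rings. They are a version, in families, of the $p$-adic Borel regulator, whose relation to Lie algebra cohomology is studied by Huber and Kings \cite{HK}. We obtain them from the Beilinson fiber square \cite{AMMN}.
\item Section \ref{sec pdiv} contains the main new step. The class $\rho_i$ of the Dieudonn\'e module of a one-dimensional $p$-divisible group is fixed by Frobenius, so it lifts to an \'etale cohomology class which is defined across all the height strata at once. An \'etale summand of height less than $i$ contributes nothing to $\rho_i$.
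\item Section \ref{sec two heights} applies this to the $p$-divisible group of Morava $E$-theory, and proves the comparison of $\zeta_{n,i}$ with $\zeta_{t,i}$.
\item Section \ref{sec failure} disproves the conjecture. Theorem \ref{torsion thm} shows that restricting to torsion spectra does not rescue it: for each $1\le s\le n-5$, the map \eqref{iota} has no retraction for some finite spectrum of type $s$.
\item Section \ref{sec comodules} returns to the tower \eqref{tower}, and shows that the splitting already fails for its derived limit in comodules.
\item Appendix \ref{appendix} states the results that we quote from the literature.
\end{enumerate}

\begin{example}
Let $t=n-1$, so that the comparison applies to every $i\ge2$. For $n=2$ it says that $\zeta_{2,2}$ has the same image as $\zeta_{1,2}=0$. This is compatible with a splitting. For $n=3$ it says that $\zeta_{3,3}$ maps to zero, but that $\zeta_{3,2}$ has the same image as the nonzero element $\zeta_{2,2}$. At every higher height there is likewise an obstruction in $\pi_{-3}$.
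\end{example}

\begin{remark}
We make no claim about $L_tS^\wedge_p\to L_tL_{K(n)}S$ when $t\le n/2$. In that range no integer $i$ satisfies $n-t<i\le t$, and our obstruction is absent.
\end{remark}

\begin{conventions}\leavevmode
\begin{itemize}
\item Rings are commutative. Outside of section \ref{sec regulator}, spectra are $p$-local. We write $S$ for the sphere and $L_h$ for $E(h)$-localization, so $L_0$ is rationalization.
\item For $h\ge1$, let $H_h$ be the Honda formal group over $k_h=\F_{p^h}$. Its automorphism group $\mathbb{S}_h$ is the unit group of the maximal order in a central division $\Q_p$-algebra $D_h$ of dimension $h^2$. Put $\G_h=\mathbb{S}_h\rtimes\Gal(k_h/\F_p)$. The associated Morava $E$-theory is $E_h$, with $\pi_0E_h=W(k_h)[[u_1,\dots,u_{h-1}]]$.
\item In the homotopy of an even periodic ring spectrum, $I_t$ is the ideal $(p,v_1,\dots,v_{t-1})$, or its part in degree zero. It does not depend on a coordinate.
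\item If a profinite group $G$ acts on a topological ring $R$, then $C(G^\bullet,R)$ is the cosimplicial ring of continuous cochains.
\item We write $x_i$ for the trace class of Theorem \ref{review lazard}, both in $H^{2i-1}_{\cts}(GL_N(\Z_p);\Q_p)$ and in $H^{2i-1}_{\cts}(\G_N;\Q_p)$. It is nonzero exactly when $i\le N$.
\item $W$ denotes the $p$-typical Witt vectors, and $\varphi$ is their Frobenius endomorphism. The {\em perfection} of an $\F_p$-algebra is its colimit along Frobenius.
\end{itemize}
\end{conventions}

\section{Witt vector cohomology of diagrams of rings.}\label{sec witt}

By a {\em diagram of rings} we mean a small category $\cY$ with a functor $y\mapsto A_y$ to rings. A cosimplicial ring is an example, with $\cY=\Delta$. In that case, derived limits over $\cY$ are calculated by the alternating sum complex.

\begin{definition}
For a diagram of rings $\cY$, put
\begin{align*}
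H^s_W(\cY)&=R^s\lim_{y\in\cY}W(A_y)[1/p],\\
H^s_\varphi(\cY)&=R^s\lim_{y\in\cY}\left(W(A_y)[1/p]\xrightarrow{\varphi-1}W(A_y)[1/p]\right),
\end{align*}
where the two-term complex is in degrees $0$ and $1$. These fit into a long exact sequence
\begin{equation}\label{les}
\dots\to H^{s-1}_W(\cY)\xrightarrow{\delta}H^s_\varphi(\cY)\xrightarrow{\nu}H^s_W(\cY)\xrightarrow{\varphi-1}H^s_W(\cY)\to\dots.
\end{equation}
We call an element of $H^s_\varphi(\cY)$ {\em negligible} if it is in the image of $\delta\circ\nu$.
\end{definition}

A functor $f:\cY'\to\cY$, together with natural ring maps $A_{f(y')}\to A'_{y'}$, induces a {\em pullback} map of the sequences \eqref{les}. Two such data which are related by a natural transformation of functors, compatible with the ring maps, induce the same pullback. Pullback preserves negligible elements. If $\varphi$ is the identity on $H^*_W(\cY)$, then $\nu$ is surjective, and so every element of $\ker\nu$ is negligible.

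\begin{definition}
A {\em complete pair} $(C,I)$ is a ring $C$ with an ideal $I$ such that $p\in I$ and $C\cong\lim_m C/I^m$. We write $\overline{C}$ for the perfection of $C/I$.
\end{definition}

The next lemma is a form of the familiar invariance of \'etale cohomology under henselian thickenings and perfection.

\begin{lemma}\label{rigidity}
For a complete pair $(C,I)$, the map $W(C)\to W(\overline C)$ induces isomorphisms on the kernel and on the cokernel of $\varphi-1$.
\end{lemma}
\begin{proof}
Let $W(I^m)$ be the kernel of the surjection $W(C)\to W(C/I^m)$. The $j$th component of $\varphi(a_0,a_1,\dots)$ is $a_j^p+pf_j(a_0,\dots,a_{j+1})$, where $f_j$ is an integral polynomial without constant term. Hence $\varphi$ carries $W(I^m)$ into $W(I^{m+1})$ for $m\ge1$. Since $W(I)=\lim_m W(I)/W(I^m)$, the map $\varphi-1$ is bijective on $W(I)$. So we may replace $C$ by the $\F_p$-algebra $A=C/I$.

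Now $\varphi$ preserves the complete Verschiebung filtrations of $W(A)$ and $W(\overline C)$. The filtration quotients are $A$ and $\overline C$, with $\varphi$ acting as Frobenius. Frobenius is locally nilpotent on the kernel and cokernel of $A\to\overline C$, so $\varphi-1$ is bijective on both. The map of two-term complexes is therefore a quasi-isomorphism on each filtration quotient, and hence in the limit.
\end{proof}

\begin{definition}
For a cosimplicial complete pair $(C^\bullet,I)$, let $\theta$ be the composite
\[ H^s_\varphi(\overline C{}^\bullet)\xleftarrow{\ \cong\ }H^s_\varphi(C^\bullet)\xrightarrow{\nu}H^s_W(C^\bullet)\to H^s(C^\bullet)[1/p].\]
The isomorphism comes from Lemma \ref{rigidity}, and the last map takes the zeroth component of a Witt vector.
\end{definition}

\begin{prop}\label{theta}
The map $\theta$ has the following properties.
\begin{enumerate}
\item It is natural in the cosimplicial complete pair.
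\item It kills negligible elements.
\item Let $G$ be a profinite group and let $(C^\bullet,I)=(C(G^\bullet,\Z_p),(p))$, so that $W(\overline C{}^\bullet)=C^\bullet$. Then $\theta=\nu$ as maps $H^*_\varphi(\overline C{}^\bullet)\to H^*_{\cts}(G;\Q_p)$.
\end{enumerate}
\end{prop}
\begin{proof}
The first claim holds by construction. The second holds because the isomorphism $H^*_\varphi(C^\bullet)\to H^*_\varphi(\overline C{}^\bullet)$ commutes with $\delta\circ\nu$, and $\nu\circ\delta=0$.

For the third, the identity of $C^b$ is a lift of Frobenius. So there is a natural ring map $\sigma:C^b\to W(C^b)$ such that $\sigma(a)$ has ghost components $(a,a,\dots)$. It satisfies $\varphi\sigma=\sigma$, and it is a section of $W(C^b)\to W(\overline C{}^b)=C^b$. Thus $\sigma$ induces the inverse of the isomorphism in the definition of $\theta$. The claim follows, since the zeroth component of $\sigma(a)$ is $a$.
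\end{proof}

\section{Regulator classes of vector bundles over the Witt vectors.}\label{sec regulator}

Let $K(R)$ be the connective algebraic $K$-theory spectrum of a ring $R$. Let $\widetilde K(R)$ be the fiber of the rank map $K(R)\to H^0(\Spec R;\Z)$. Here and below we identify abelian groups with their Eilenberg--Mac~Lane spectra.

\begin{lemma}\label{k lemma}
There is an equivalence, natural in the perfect $\F_p$-algebra $A$,
\[\widetilde K(W(A))^\wedge_p[1/p]\simeq\prod_{i\ge1}\Sigma^{2i-1}W(A)[1/p].\]
\end{lemma}
\begin{proof}
The homotopy groups of $\widetilde K(A)$ are $\Z[1/p]$-modules. In positive degrees this is Theorem \ref{review k}(2). In degree zero, we may assume by a colimit argument that $A$ is the perfection of a finitely generated $\F_p$-algebra $A_0$. The $\gamma$-filtration of $\widetilde K_0(A_0)$ is finite, and Frobenius acts as the Adams operation $\psi^p$, which is $p^j$ on the $j$th quotient, $j\ge1$ (see \cite[section II.4]{Weibel}). So $p$ is invertible on the colimit $\widetilde K_0(A)$.

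It follows that $\widetilde K(W(A))^\wedge_p$ is the $p$-completion of the relative $K$-theory $K(W(A),(p))$. By Theorem \ref{review k}(1), after inverting $p$ this is $\Sigma HC(W(A))^\wedge_p[1/p]$.

The cotangent complex of $A$ over $\F_p$ vanishes, so $HH(A/\F_p)\simeq A$. Hence the circle-equivariant augmentation $HH(W(A))\to W(A)$ is a $p$-adic equivalence. Taking homotopy orbits gives a natural equivalence $HC(W(A))^\wedge_p\simeq\bigoplus_{j\ge0}\Sigma^{2j}W(A)$. For degree reasons this sum is also a product, and it remains so after inverting $p$.
\end{proof}

\begin{definition}
Let $\cY$ be a diagram of perfect $\F_p$-algebras. A {\em bundle} $M$ on $\cY$ is a functor assigning to each $y$ a finitely generated projective $W(A_y)$-module $M_y$, of a fixed constant rank, such that each morphism $y\to y'$ induces an isomorphism $W(A_{y'})\otimes_{W(A_y)}M_y\cong M_{y'}$.
\end{definition}

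For example, suppose that a profinite group $G$ acts continuously on a finite field $k$ of characteristic $p$. Then a bundle on $C(G^\bullet,k)$ is a continuous semilinear representation of $G$ on a finite free $W(k)$-module, and $H^*_W(C(G^\bullet,k))=H^*_{\cts}(G;W(k)[1/p])$.

\begin{theorem}\label{regulator}
For each $i\ge1$ there are classes $\rho_i(M)\in H^{2i-1}_W(\cY)$, defined for all bundles $M$ on all diagrams $\cY$ of perfect $\F_p$-algebras, with these properties:
\begin{enumerate}
\item They commute with pullback. In particular, $\rho_i(\varphi^*M)=\varphi(\rho_i(M))$.
\item They are additive in short exact sequences of bundles.
\item If $M$ is the bundle on $C(GL_N(\Z_p)^\bullet,\F_p)$ given by the standard representation, then $\rho_i(M)=x_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\em Construction.} The bundles on $\cY$ form an exact category $\mathcal V$. Evaluation at the objects of $\cY$ gives a map $K(\mathcal V)\to\holim_yK(W(A_y))$. The image of $[M]-\rank(M)$ has rank zero, so it lifts to $\pi_0\holim_y\widetilde K(W(A_y))$. The lift is unique, since a homotopy limit of abelian groups has no $\pi_1$. Lemma \ref{k lemma} carries this lift to an element $(\rho_i(M))_{i}$ of $\prod_{i\ge1}H^{2i-1}_W(\cY)$.

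These classes commute with pullback, are additive, and vanish on trivial bundles. The formula for $\varphi^*M$ is the case of pullback along the Frobenius maps $A_y\to A_y$. We will show that (3) holds up to a nonzero scalar depending only on $i$. Dividing by that scalar then proves the theorem.

{\em The class of the standard representation is a multiple of $x_i$.} Call this class $\rho_{i,N}$. By Theorem \ref{review lazard} it lies in the exterior algebra $\Lambda_{\Q_p}(x_1,\dots,x_N)$. Under block sum of matrices, $x_j$ pulls back to $x_j\otimes1+1\otimes x_j$, and $\rho_{i,N+N'}$ pulls back to $\rho_{i,N}\otimes1+1\otimes\rho_{i,N'}$. So the $\rho_{i,N}$ are the restrictions of one primitive element of degree $2i-1$ in the Hopf algebra $\Lambda_{\Q_p}(x_1,x_2,\dots)$. Thus $\rho_{i,N}=\lambda_ix_i$, with $\lambda_i\in\Q_p$ independent of $N$.

{\em The scalar $\lambda_i$ is nonzero.} Put $\mathcal K=\widetilde K(\Z_p)^\wedge_p$. Its homotopy groups are finitely generated $\Z_p$-modules by Theorem \ref{review k}(3), so its $k$-invariants have finite order. By Lemma \ref{k lemma}, $\pi_{2i-1}\mathcal K$ has rank one. Hence there is a map $e:\mathcal K\to\Sigma^{2i-1}\Z_p$ which is nonzero on $\pi_{2i-1}$. It defines an element of infinite order in $H^{2i-1}(\Omega^\infty\mathcal K;\Z_p)$.

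Let $B$ be the nerve of the {\em discrete} group $GL_N(\Z_p)$. The space $\Omega^\infty\mathcal K$ is the $p$-completion of $BGL(\Z_p)^+$. By homological stability (Theorem \ref{review k}(3)), we may fix $N$ so large that the pullback $e_B\in H^{2i-1}(B;\Z_p)$ of $e$ has infinite order.

For a set $T$, the projections $\Z_p^T\to\Z_p$ give a composite, natural in $T$,
\[\widetilde K(W(\F_p^T))^\wedge_p=\widetilde K(\Z_p^T)^\wedge_p\to\mathcal K^T\xrightarrow{e}\Sigma^{2i-1}\Z_p^T.\]
Invert $p$, let $T$ run over the sets of simplices of a simplicial set $X$, and totalize. By Lemma \ref{k lemma} we get a homomorphism, natural in $X$,
\[\epsilon:\prod_{j\ge1}\left(H^{2j-1}(X;\Z_p)[1/p]\right)\to H^{2i-1}(X;\Z_p)[1/p].\]
It vanishes on each factor with $j<i$, because $H^{2i-1}(K(\Z_p,2j-1);\Z_p)$ is finite. It vanishes on the product of the factors with $j>i$, because restriction to the $2i$-skeleton kills those factors and is injective on the target.

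Now take $X=B$, and let $M$ be the bundle on $\F_p^{B_\bullet}$ given by the standard representation. The image of $[M]-N$ in $\pi_0\Tot\mathcal K^{B_\bullet}$ is the canonical map $B\to\Omega^\infty\mathcal K$. So $\epsilon$ sends $(\rho_j(M))_j$ to $e_B\ne0$, and therefore $\rho_i(M)\ne0$. But $\rho_i(M)$ is the image of $\lambda_ix_i$ under the inclusion of continuous cochains into all cochains. Hence $\lambda_i\ne0$.
\end{proof}

\section{Characteristic classes of $p$-divisible groups.}\label{sec pdiv}

\begin{definition}
Let $h\ge1$ and $d\ge0$. We define two diagrams of perfect $\F_p$-algebras\footnote{To obtain small categories, allow only rings $A$ of cardinality at most that of the continuum, and pass to skeleta. All the rings to which we apply these definitions satisfy this bound.}.
\begin{itemize}
\item An object of $\cM_h$ is a perfect $\F_p$-algebra $A$ with a $p$-divisible group $G$ over $A$ of height $h$ and dimension one. We do {\em not} assume that $G$ is connected.
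\item An object of $\cN_{h,d}$ is a perfect $\F_p$-algebra $A$ with a one-dimensional formal group $H$ of exact height $h$ and an \'etale $p$-divisible group $T$ of height $d$. We identify $H$ with its $p$-divisible group.
\end{itemize}
In both cases, a morphism is a ring map together with isomorphisms from the base-changed groups to the groups on the target.
\end{definition}

The Dieudonn\'e module (Theorem \ref{review pdiv}) defines a bundle $\D(G)$ on $\cM_h$, and bundles $\D(H)$ and $\D(T)$ on $\cN_{h,d}$.

\begin{prop}\label{frobenius fixed}
The class $\rho_i(\D(G))\in H^{2i-1}_W(\cM_h)$ is fixed by $\varphi$.
\end{prop}
\begin{proof}
The invertible $A$-module $L=\Lie G$ has a functorial lift to an invertible $W(A)$-module $\widetilde L$, obtained by applying the Teichm\"uller map to its transition functions. So we have exact sequences, natural in $(A,G)$,
\[0\to(\varphi^{-1})^*\D(G)\xrightarrow{V}\D(G)\to L\to0,\qquad 0\to\widetilde L\xrightarrow{p}\widetilde L\to L\to0.\]
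The fiber product $P=\D(G)\times_L\widetilde L$ fits into exact sequences
\[0\to(\varphi^{-1})^*\D(G)\to P\to\widetilde L\to0,\qquad 0\to\widetilde L\to P\to\D(G)\to0.\]
In particular $P$ is a bundle. By additivity, $\rho_i((\varphi^{-1})^*\D(G))=\rho_i(\D(G))$. Now apply Theorem \ref{regulator}(1).
\end{proof}

\begin{definition}
Using Proposition \ref{frobenius fixed} and the exact sequence \eqref{les}, choose once and for all an element $c_{h,i}\in H^{2i-1}_\varphi(\cM_h)$ with $\nu(c_{h,i})=\rho_i(\D(G))$.

A compatible family $G$ of one-dimensional $p$-divisible groups of height $h$ on a diagram $\cY$ of perfect $\F_p$-algebras is a functor $\cY\to\cM_h$. We write $c_{h,i}(G)\in H^{2i-1}_\varphi(\cY)$ for the pullback of $c_{h,i}$.
\end{definition}

Put $\Pi=\G_h\times GL_d(\Z_p)$. This is the automorphism group of the object $y_0=(k_h,H_h,(\Q_p/\Z_p)^d)$ of $\cN_{h,d}$. The action gives a cosimplicial object $y^\bullet$ of $\cN_{h,d}$, with $y^0=y_0$ and with underlying cosimplicial ring $C(\Pi^\bullet,k_h)$.

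\begin{lemma}\label{stratum}
The pullback maps
\[H^*_W(\cN_{h,d})\to H^*_W(C(\Pi^\bullet,k_h))\leftarrow H^*_W(C(\Pi^\bullet,\F_p))=H^*_{\cts}(\Pi;\Q_p)\]
are isomorphisms. In particular, $\varphi$ is the identity on all of these groups.
\end{lemma}
\begin{proof}
By Theorem \ref{review lazard}, the Galois group acts trivially on the rational cohomology of $\mathbb{S}_h\times GL_d(\Z_p)$. Taking Galois invariants shows that the right-hand map is an isomorphism.

The left-hand map is an instance of faithfully flat descent, as follows. For any object $y$, the coproduct $y\sqcup y_0$ exists. Its ring classifies a map from $k_h$, an isomorphism $H\cong H_h$, and a trivialization of $T$. By Theorem \ref{review pdiv}(2), that ring is a pro-(finite \'etale) $\Pi$-torsor over $A_y$, so it is perfect and faithfully flat over $A_y$. In particular $y^b$ is the coproduct of $b+1$ copies of $y_0$.

Put $\mathcal F(y)=W(A_y)[1/p]$ and $\mathcal F^b(y)=\mathcal F(y\sqcup y^b)$. Then $\mathcal F\to\mathcal F^\bullet$ is a resolution. Indeed, before inverting $p$, it is a complex of $p$-complete torsion-free groups whose reduction mod $p$ is an exact Amitsur complex. So it suffices to show that
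\[R\lim_{\cN_{h,d}}\mathcal F^b\to R\lim_\Delta\mathcal F^b(y^\bullet)\]
is an equivalence for each $b$. The target is $\mathcal F(y^b)$, by the same resolution applied to the object $y^b$. The source is also $\mathcal F(y^b)$. This is because $y\mapsto y\sqcup y^b$ is a left adjoint functor to the category of objects under $y^b$, so restriction along it preserves derived limits, and that category has the initial object $y^b$.
\end{proof}

\begin{theorem}\label{whitney}
Let $h,i\ge1$.
\begin{enumerate}
\item For the tautological formal group $H$ on $C(\G_h^\bullet,k_h)$, we have $\nu(c_{h,i}(H))=x_i$.
\item If $i>d$, then $c_{h+d,i}(H\oplus T)-c_{h,i}(H)\in H^{2i-1}_\varphi(\cN_{h,d})$ is negligible.
\end{enumerate}
\end{theorem}
\begin{proof}\leavevmode
\begin{enumerate}
\item The bundle $\D(H)$ is the semilinear representation $\D(H_h)$ of $\G_h$. Let $U$ be the underlying $\Z_p$-linear representation. It has rank $h^2$, so $U[1/p]$ is free of rank one over $D_h$. The trace of an element of $D_h$ on $U[1/p]$ is thus $h$ times its reduced trace. Hence $x_i$ pulls back to $hx_i$ along $\G_h\to GL(U)$, and Theorem \ref{regulator} gives $\rho_i(W(k_h)\otimes_{\Z_p}U)=hx_i$.

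On the other hand, there is an isomorphism of semilinear representations
\[W(k_h)\otimes_{\Z_p}U\cong\bigoplus_{j=0}^{h-1}(\varphi^j)^*\D(H_h).\]
By Proposition \ref{frobenius fixed}, all the summands have the same class $\rho_i$. So $\rho_i(\D(H))=x_i$.
\item By additivity, $\nu$ sends the difference to $\rho_i(\D(T))$. On $C(\Pi^\bullet,k_h)$, the bundle $\D(T)$ is pulled back from the standard representation of $GL_d(\Z_p)$. Its class is therefore the pullback of $x_i\in H^{2i-1}_{\cts}(GL_d(\Z_p);\Q_p)$, which is zero since $i>d$. By Lemma \ref{stratum}, $\rho_i(\D(T))$ is already zero on $\cN_{h,d}$. By the same lemma $\varphi$ is the identity on $H^*_W(\cN_{h,d})$, so every element of $\ker\nu$ is negligible.\qedhere
\end{enumerate}
\end{proof}

\section{Rational homotopy classes at two heights.}\label{sec two heights}

Fix integers $0<t<n$. Define cosimplicial commutative ring spectra by
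\[X_h^b=L_{K(h)}\left(E_h^{\wedge(b+1)}\right),\qquad Z^b=L_{K(t)}\left(X_n^b\wedge X_t^b\right).\]
They have coaugmentations from $L_{K(h)}S$ and from $L_{K(t)}(L_{K(n)}S\wedge L_{K(t)}S)\simeq L_{K(t)}L_{K(n)}S$, respectively. The maps $X_n^\bullet\to Z^\bullet\leftarrow X_t^\bullet$ are compatible with the canonical maps
\[L_{K(n)}S\to L_{K(t)}L_{K(n)}S\leftarrow L_{K(t)}S.\]
By Theorem \ref{review E}(1), we have $\pi_0X_h^b=C(\G_h^b,W(k_h))[[u_1,\dots,u_{h-1}]]$. So $X_h^b$ is even periodic and Landweber exact, and $(\pi_0X_h^\bullet,I_j)$ is a cosimplicial complete pair for each $1\le j\le h$.

\subsection{Reduction to cosimplicial rings.}

\begin{lemma}\label{collapse}
Each $Z^b$ is even periodic, and $(\pi_0Z^\bullet,I_t)$ is a cosimplicial complete pair. There are isomorphisms
\[\pi_{-s}L_0L_{K(h)}S\cong H^s(\pi_0X_h^\bullet)[1/p],\qquad\pi_{-s}L_0L_{K(t)}L_{K(n)}S\cong H^s(\pi_0Z^\bullet)[1/p],\]
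compatible with the maps $X_n^\bullet\to Z^\bullet\leftarrow X_t^\bullet$.
\end{lemma}
\begin{proof}
A smash product of two even periodic Landweber exact ring spectra is again one, and its $\pi_0$ classifies isomorphisms between the two formal groups. Also $X_n^b\wedge X_t^b$ is $E(t)$-local, being an $E_t$-module. By Theorem \ref{review E}(2), $\pi_*Z^b$ is the $I_t$-adic completion of $\pi_*(X_n^b\wedge X_t^b)$. This proves the first sentence.

Theorem \ref{review E}(3), applied to the exact functor $L_0L_{K(h)}$, gives $L_0L_{K(h)}S\simeq\Tot L_0X_h^\bullet$. Apply the same theorem in each variable to the bicosimplicial spectrum $L_0L_{K(t)}(X_n^a\wedge X_t^b)$, and pass to the diagonal. This gives $L_0L_{K(t)}L_{K(n)}S\simeq\Tot L_0Z^\bullet$.

Let $Y^\bullet$ be $X_h^\bullet$ or $Z^\bullet$. It remains to show that $H^s(\pi_{2j}Y^\bullet)[1/p]=0$ for $j\ne0$. The Bousfield--Kan spectral sequence of $L_0Y^\bullet$ is then concentrated on one line, so it collapses and converges completely to the stated answer.

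Put $z=1+p$, and let $\psi$ be the Adams operation on $E_h$ which is the identity on $\pi_0$ and multiplication by $z$ on $\pi_2$. It is the ring automorphism coming from the automorphism $[z]$ of the formal group. Applying $\psi$ in every smash factor gives an automorphism of $Y^\bullet$. Isomorphisms of formal groups commute with $[z]$, so this automorphism is the identity on $\pi_0Y^b$, and it is multiplication by $z^j$ on $\pi_{2j}Y^b$.

On the other hand, any two maps of commutative algebras induce cosimplicially homotopic maps of Amitsur complexes. Such homotopies persist under levelwise functors and smash products. So our automorphism is the identity on $H^s(\pi_{2j}Y^\bullet)$, and this group is killed by $z^j-1$.
\end{proof}

\begin{definition}
Let $\zeta_{h,i}\in\pi_{1-2i}L_0L_{K(h)}S\cong H^{2i-1}_{\cts}(\G_h;\pi_0E_h)[1/p]$ be the image of $x_i$ under the map induced by $\Z_p\to\pi_0E_h$.
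\end{definition}

\begin{lemma}[{\cite{BSSW}}]\label{nonzero}
If $i\le h$, then $\zeta_{h,i}\ne0$.
\end{lemma}
\begin{proof}
Map $\pi_0E_h$ to the Lubin--Tate ring over $\overline{\F}_p$, apply the retraction of Theorem \ref{review bssw}, and then apply a $\Z_p$-linear retraction $W(\overline{\F}_p)\to\Z_p$. The result is a continuous $\mathbb{S}_h$-equivariant retraction of $\Z_p\to\pi_0E_h$. The class $x_i$ is nonzero on $\mathbb{S}_h$, so $\zeta_{h,i}$ is nonzero.
\end{proof}

\subsection{The comparison theorem.}

Since $\pi_0X_h^b$ is $I_h$-adically complete, Weierstrass preparation shows that
\[G_h[p^m]=\Spec\left(\pi_0X_h^b[[x]]/([p^m](x))\right)\]
is a finite free group scheme of rank $p^{hm}$. These form a one-dimensional $p$-divisible group $G_h$ of height $h$, compatibly with the cosimplicial structure maps. We use the same symbol for its base changes. Modulo $I_h$, it is the tautological formal group on $C(\G_h^\bullet,k_h)$.

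Let $Q^\bullet$ be the perfection of $\pi_0Z^\bullet/I_t$. Both $G_n$ and $G_t$ are defined over $Q^\bullet$. The next lemma is the usual splitting of the connected-\'etale sequence over a perfect base.

\begin{lemma}\label{split}
Over $Q^\bullet$ there is an isomorphism $G_n\cong G_t\oplus T$, compatible with the cosimplicial structure maps, where $T$ is \'etale of height $n-t$.
\end{lemma}
\begin{proof}
Over $\pi_0X_n^b/I_t$, the series $[p^m](x)$ is divisible by $x^{p^{tm}}$, and the coefficient of $x^{p^{tm}}$ is a unit times a power of $u_t$. So its Weierstrass polynomial is $x^{p^{tm}}g(x)$, where $g(0)$ is a unit times a power of $u_t$.

Put $A=\pi_0Z^b/I_t$. The formal group of $Z^b$ is a base change both of the formal group of $X_n^b$ and of that of $X_t^b$. By the latter description it has exact height $t$ over $A$, so $u_t$ is invertible in $A$. Therefore, over $A$,
\[G_n[p^m]=\Spec A[x]/(x^{p^{tm}})\ \sqcup\ \Spec A[x]/(g(x)).\]
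The first piece is the kernel of the $tm$-fold Frobenius on the formal group of $Z^b$ over $A$, and this is $G_t[p^m]$. Thus $G_t[p^m]$ is an infinitesimal, open and closed subgroup of $G_n[p^m]$. The quotient $T[p^m]$ is finite \'etale of rank $p^{(n-t)m}$.

Now base change to $Q^b$. The scheme $T[p^m]$ is then perfect, and $G_n[p^m]\to T[p^m]$ is a universal homeomorphism. So the perfection of $G_n[p^m]$ is a group scheme mapping isomorphically to $T[p^m]$. This gives a homomorphic section which is natural in $m$ and in $b$.
\end{proof}

\begin{theorem}\label{relation}
If $0<t<n$ and $i>n-t$, then $\zeta_{n,i}$ and $\zeta_{t,i}$ have the same image in $\pi_{1-2i}L_0L_{K(t)}L_{K(n)}S$.
\end{theorem}
\begin{proof}
We first show that, for the complete pair $(\pi_0X_h^\bullet,I_j)$ with $1\le j\le h$,
\begin{equation}\label{zeta is c}
\theta(c_{h,i}(G_h))=\zeta_{h,i}.
\end{equation}
The identity of $\pi_0X_h^\bullet$ is a map of pairs $(\pi_0X_h^\bullet,I_j)\to(\pi_0X_h^\bullet,I_h)$. By naturality of $\theta$ and of $c_{h,i}$, the left side of \eqref{zeta is c} does not depend on $j$. So we take $j=h$.

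Choose $\tilde x\in H^{2i-1}_\varphi(C(\G_h^\bullet,\F_p))$ with $\nu(\tilde x)=x_i$, and let $\tilde x'$ be its pullback to $C(\G_h^\bullet,k_h)$. Parts (1) and (3) of Proposition \ref{theta} give $\theta(\tilde x')=\zeta_{h,i}$. By Theorem \ref{whitney}(1), the element $c_{h,i}(G_h)-\tilde x'$ lies in $\ker\nu$. It is negligible by Lemma \ref{stratum}, so $\theta$ kills it. This proves \eqref{zeta is c}.

Now use the maps of cosimplicial complete pairs
\[(\pi_0X_n^\bullet,I_t)\to(\pi_0Z^\bullet,I_t)\leftarrow(\pi_0X_t^\bullet,I_t).\]
By \eqref{zeta is c} and naturality, the images of $\zeta_{n,i}$ and $\zeta_{t,i}$ in $H^{2i-1}(\pi_0Z^\bullet)[1/p]$ differ by $\theta$ of the element
\[c_{n,i}(G_n)-c_{t,i}(G_t)\in H^{2i-1}_\varphi(Q^\bullet).\]
By Lemma \ref{split}, this element is the pullback of $c_{n,i}(H\oplus T)-c_{t,i}(H)$ along the functor $\Delta\to\cN_{t,n-t}$ given by $(Q^\bullet,G_t,T)$. It is negligible by Theorem \ref{whitney}(2), so $\theta$ kills it. Lemma \ref{collapse} turns the resulting equality into the claimed one.
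\end{proof}

\section{Failure of weak chromatic splitting.}\label{sec failure}

\subsection{Finite spectra of type zero.}

\begin{theorem}\label{main thm}
Let $p$ be any prime, let $n/2<t<n$, and let $F$ be a finite spectrum with nonzero rational homology. Then $\iota:L_tF^\wedge_p\to L_tL_{K(n)}F$ has no retraction in the stable homotopy category.
\end{theorem}
\begin{proof}
Put $i=n-t+1$, so that $n-t<i\le t$. Let $m$ be the least integer with $\pi_mL_0F\ne0$, and choose a nonzero $f\in\pi_mL_0F$. Since $F$ is finite, smashing with $F$ commutes with all our localizations. So we have elements
\begin{align*}
a=\zeta_{n,i}\otimes f&\in\pi_{m+1-2i}L_0L_{K(n)}F=\pi_{m+1-2i}L_0(L_tL_{K(n)}F),\\
b=\zeta_{t,i}\otimes f&\in\pi_{m+1-2i}L_0L_{K(t)}F=\pi_{m+1-2i}L_0L_{K(t)}(L_tF^\wedge_p).
\end{align*}
By Lemma \ref{nonzero} and the rational K\"unneth isomorphism, $b\ne0$. Let $\tau:L_0\to L_0L_{K(t)}$ be the natural transformation given by localization. Theorem \ref{relation} gives $\tau(a)=\iota_*(b)$.

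Suppose that $r$ is a retraction of $\iota$. The element $r_*(a)$ lies in the group $\pi_{m+1-2i}L_0F^\wedge_p=\Q_p\otimes\pi_{m+1-2i}F$, which is zero by the choice of $m$. Hence
\[b=r_*\iota_*(b)=r_*\tau(a)=\tau r_*(a)=0,\]
a contradiction.
\end{proof}

\begin{corollary}\label{main cor}
Let $p$ be any prime and let $n\ge1$. The weak chromatic splitting conjecture holds at height $n$ and the prime $p$ if and only if $n\le2$. The strong conjecture is false for all $n\ge3$ and all $p$.
\end{corollary}
\begin{proof}
If $n\ge3$, then $t=n-1$ satisfies $n/2<t<n$, so Theorem \ref{main thm} applies. The cases $n\le2$ are the known results recalled in the introduction. The strong conjecture includes the weak one.
\end{proof}

\begin{remark}
There is no conflict with the $K(n-1)$-local retraction of \cite{BMR}. Theorem \ref{main thm} says that, for $n\ge3$, it is not the localization of any retraction of \eqref{iota}. The two results can also be combined. When $p-1\nmid n-1$, they show that $L_0L_{K(n)}S\to L_0L_{K(n-1)}L_{K(n)}S$ is nonzero on $\zeta_{n,i}$ for all $2\le i\le n-1$. For $n=3$ this recovers the main theorem of \cite{OAIrational}.
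\end{remark}

\subsection{Finite spectra of positive type.}

By a {\em generalized Moore spectrum of type $s$} we mean a finite spectrum $M$ with a map $\eta:S\to M$ inducing an isomorphism $BP_*/J\cong BP_*M$, where $J=(p^{e_0},v_1^{e_1},\dots,v_{s-1}^{e_{s-1}})$. They exist with all the exponents $e_j$ arbitrarily large \cite[section 4]{HSmemoir}.

\begin{theorem}\label{torsion thm}
Let $p$ be any prime, and let $1\le s\le n-5$. If $M$ is a generalized Moore spectrum of type $s$ whose exponents are all sufficiently large, then $L_{n-1}M\to L_{n-1}L_{K(n)}M$ has no retraction.
\end{theorem}
\begin{proof}
Put $t=n-1$. We use the Bousfield--Kan spectral sequences of $X_t^\bullet$ and $X_t^\bullet\wedge M$. Their $E_2$-terms are $H^*_{\cts}(\G_t;\pi_*E_t)$ and $H^*_{\cts}(\G_t;\pi_*E_t/J)$. Both vanish in odd internal degrees. In internal degree $2j$ both are killed by $(1+p)^j-1$, since central elements act trivially on group cohomology.

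Clearing denominators in Theorem \ref{relation}, we find $a\in\pi_{-3}L_{K(n)}S$ and $b\in\pi_{-3}L_{K(t)}S$ with the same image in $\pi_{-3}L_{K(t)}L_{K(n)}S$, such that $b$ rationalizes to a nonzero multiple of $\zeta_{t,2}$. The filtration quotients of $\pi_{-3}L_{K(t)}S$ in filtrations less than $3$ are torsion. After multiplying $a$ and $b$ by a power of $p$, we may therefore assume that $b$ is represented by an element $\beta\in H^3_{\cts}(\G_t;\pi_0E_t)$ of infinite order.

We claim that $\eta b\in\pi_{-3}L_{K(t)}M$ has filtration exactly $3$ when the exponents are large. For degree reasons, the only differential that can hit the reduction of $\beta$ is a $d_3$ from internal degree $-2$, and its source is killed by $p$. So it suffices that $p\beta$ be nonzero modulo $J$. The groups $H^*_{\cts}(\G_t;\pi_0E_t/I_t^m)$ are finite in each degree, so their limit over $m$ is $H^*_{\cts}(\G_t;\pi_0E_t)$. Hence $p\beta$ is nonzero modulo $I_t^m$ for some $m$. This proves the claim whenever all $e_j\ge m$.

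If there were a retraction $r$, then by naturality of $K(t)$-localization, $\eta b$ would be the image of $r_*(\eta a)\in\pi_{-3}L_tM$. We finish by showing that every element of $\pi_{-3}L_tM$ has filtration at least $4$ in the $E_t$-based Adams spectral sequence, which maps to the spectral sequence of $X_t^\bullet\wedge M$.

The sequence $v_s,\dots,v_t$ is regular on $BP_*/J$, and it has length $t+1-s\ge5$. So the local cohomology $H^j_{I_{t+1}}(BP_*/J)$ vanishes for $j<5$. By Theorem \ref{review comodules}(2), the $E_2$-term of the $E_t$-based Adams spectral sequence of $M$ agrees with $\Ext_{BP_*BP}(BP_*,BP_*/J)$ in filtrations at most $3$. The latter vanishes in negative stems.
\end{proof}

\section{Derived limits in comodule categories.}\label{sec comodules}

Let $E=E_n$. Let $\Lambda=R\lim_j^{E_*E}E_*/I_n^j$ be the derived limit of the tower \eqref{tower}, as an object of the derived category of graded $E_*E$-comodules. Its cohomology is the input for the spectral sequence of Hopkins and Sadofsky. The maps $E_*\otimes_\Z\Z_p\to E_*/I_n^j$ induce a unit map $E_*\otimes_\Z\Z_p\to\Lambda$. For $t<n$, write $N\mapsto N|_t$ for the exact restriction functor to $(E_t)_*E_t$-comodules of Theorem \ref{review comodules}(1). It is the algebraic counterpart of $L_t$.

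\begin{lemma}\label{model}
The complex of comodules $E_*X_n^\bullet$ represents $\Lambda$.
\end{lemma}
\begin{proof}
Since $X_n^b$ is an $E$-module and $I_n$ is invariant, $E_*X_n^b/I_n^j$ is the extended comodule on $\pi_*X_n^b/I_n^j$. As $b$ varies, these comodules form the cobar resolution of $E_*/I_n^j$. The extended comodule functor is exact and has an exact left adjoint, so it commutes with derived limits. For fixed $b$, the tower $\pi_*X_n^b/I_n^j$ is surjective with limit $\pi_*X_n^b$. Thus $R\lim_j^{E_*E}E_*X_n^b/I_n^j=E_*X_n^b$, and the lemma follows.
\end{proof}

\begin{theorem}\label{algebraic thm}
Let $p$ be any prime, and let $n/2<t<n$. Then the unit map $\iota:(E_t)_*\otimes_\Z\Z_p\to\Lambda|_t$ has no retraction in the derived category of graded $(E_t)_*E_t$-comodules.
\end{theorem}
\begin{proof}
Put $i=n-t+1$ and $R=(E_t)_*$. For a bounded-below cochain complex $N$ of comodules, put
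\begin{align*}
\Phi(N)&=\Q\otimes H^{2i-1}\,\mathbf{R}\!\Hom(R,N),\\
\Psi(N)&=\Q\otimes H^{2i-1}\holim_j\mathbf{R}\!\Hom(R,N\otimes^{\mathbf L}_RR/I_t^j),
\end{align*}
where $\Hom$ denotes degree-preserving comodule maps. There is a natural transformation $\tau:\Phi\to\Psi$. When the terms of $N$ are $R$-flat, $\Phi$ is calculated by the cobar complex of $N$, and $\Psi$ by its $I_t$-adic completion.

For $N=R\otimes\Z_p$, the rationalized cobar complex is $\Q_p$ tensored with the Amitsur complex of $\Q\to\Q\otimes R$. So $\Phi(R\otimes\Z_p)=0$. The completed cobar complex is $\pi_0X_t^\bullet$, so $\Psi(R\otimes\Z_p)$ contains the nonzero element $\zeta_{t,i}$.

By Lemma \ref{model}, $\Lambda|_t$ is represented by $(E_t)_*X_n^\bullet$, whose terms are flat by Landweber exactness. Its cobar complex is the double complex $\pi_0(E_t^{\wedge(a+1)}\wedge X_n^b)$. This receives a map from $\pi_0X_n^\bullet$, so $\zeta_{n,i}$ defines an element of $\Phi(\Lambda|_t)$. The completed double complex has diagonal $\pi_0Z^\bullet$. By the Eilenberg--Zilber theorem, $\Psi(\Lambda|_t)=H^{2i-1}(\pi_0Z^\bullet)[1/p]$.

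Theorem \ref{relation} now says that $\tau(\zeta_{n,i})=\iota_*(\zeta_{t,i})$. A retraction $r$ would give $\zeta_{t,i}=\tau r_*(\zeta_{n,i})=0$, a contradiction.
\end{proof}

\appendix
\section{Review of the results quoted from the literature.}\label{appendix}

None of the theorems in this appendix is new.

\begin{theorem}[Lazard {\cite[V.2.4]{Lazard65}}, Koszul \cite{Koszul}]\label{review lazard}
For a compact $p$-adic Lie group $G$, there is a natural isomorphism $H^*_{\cts}(G;\Q_p)\cong H^*(\Lie G;\Q_p)^G$.

Let $B$ be a central simple $\Q_p$-algebra of dimension $N^2$, regarded as a Lie algebra. Let $x_i\in H^{2i-1}(B;\Q_p)$ be the class of the cocycle
\[(b_1,\dots,b_{2i-1})\mapsto\sum_{\sigma}\operatorname{sgn}(\sigma)\operatorname{Trd}(b_{\sigma(1)}\cdots b_{\sigma(2i-1)}),\]
where $\operatorname{Trd}$ is the reduced trace. Then $H^*(B;\Q_p)=\Lambda_{\Q_p}(x_1,\dots,x_N)$, and $x_i=0$ for $i>N$.
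\end{theorem}

Algebra automorphisms of $B$ fix these cocycles. So each of $GL_N(\Z_p)$, $\mathbb{S}_N$ and $\G_N$ has rational cohomology $\Lambda_{\Q_p}(x_1,\dots,x_N)$, and products of these groups satisfy the K\"unneth formula.

\begin{theorem}[Algebraic $K$-theory]\label{review k}\leavevmode
\begin{enumerate}
\item {\rm (Antieau--Mathew--Morrow--Nikolaus \cite[Theorem A]{AMMN}, after Beilinson.)} For rings $R$ which are henselian along $(p)$, there is a natural equivalence $K(R,(p))^\wedge_p[1/p]\simeq\Sigma HC(R)^\wedge_p[1/p]$. Here $HC(R)=HH(R/\Z)_{hS^1}$.
\item {\rm (Hiller \cite{Hiller}, Kratzer \cite{Kratzer}.)} If $A$ is a perfect $\F_p$-algebra and $j>0$, then $K_j(A)$ is a $\Z[1/p]$-module.
\item The homotopy groups of $K(\Z_p)^\wedge_p$ are finitely generated $\Z_p$-modules {\rm \cite[section VI.7]{Weibel}}. In each degree, the map of discrete groups $GL_N(\Z_p)\to GL(\Z_p)$ induces an isomorphism on integral homology for large $N$ {\rm \cite{vdK}}.
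\end{enumerate}
\end{theorem}

\begin{theorem}[Formal and $p$-divisible groups]\label{review pdiv}\leavevmode
\begin{enumerate}
\item {\rm (\cite{BBM}; see \cite[section 6]{Lau}.)} The covariant Dieudonn\'e module $\D(G)$ of a $p$-divisible group $G$ over a perfect $\F_p$-algebra $A$ is a finitely generated projective $W(A)$-module whose rank is the height of $G$. It has a natural injective $\varphi^{-1}$-linear endomorphism $V$ with cokernel $\Lie G$. The functor $\D$ is additive and commutes with base change.
\item {\rm (Lazard; see \cite[section 5]{Goerss}.)} The scheme of isomorphisms between two one-dimensional formal groups of exact height $h$ over an $\F_p$-algebra $A$ is a sequential limit of surjective finite \'etale covers of $\Spec A$. For two copies of $H_h$ over $k_h$, it is the profinite constant group $\mathbb{S}_h$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Morava $E$-theory]\label{review E}\leavevmode
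\begin{enumerate}
\item {\rm (\cite{GH}, \cite{DH}.)} The spectrum $E_h$ is a commutative ring spectrum on which $\G_h$ acts, and
\[\pi_*L_{K(h)}(E_h^{\wedge(\bullet+1)})\cong C(\G_h^\bullet,\pi_*E_h),\]
compatibly with the action of $\G_h$ on the Lubin--Tate formal group.
\item {\rm (From \cite[Proposition 7.10]{HSmemoir}.)} If $Y$ is Landweber exact and $E(h)$-local, then $\pi_*L_{K(h)}Y$ is the $I_h$-adic completion of $\pi_*Y$.
\item {\rm (Hopkins--Ravenel \cite[chapter 8]{Ravenel}; see \cite[sections 3 and 4]{Mathew}.)} The $\Tot$ tower of $E_h^{\wedge(\bullet+1)}$ is pro-constant with value $L_hS$. Consequently $\Phi(L_hS)\simeq\Tot\Phi(E_h^{\wedge(\bullet+1)})$ for every exact endofunctor $\Phi$ of the $\infty$-category of spectra.
\end{enumerate}
\end{theorem}

\begin{theorem}[Barthel--Schlank--Stapleton--Weinstein {\cite[Proposition 2.5.1]{BSSW}}]\label{review bssw}
The inclusion of $W(\overline{\F}_p)$ into the height $h$ Lubin--Tate ring over $\overline{\F}_p$ has a continuous additive retraction which is equivariant for the Morava stabilizer group.
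\end{theorem}

\begin{theorem}[Hovey--Strickland \cite{HScomodules,HSlocal}]\label{review comodules}\leavevmode
\begin{enumerate}
\item For $0<t\le n$, there is an exact functor from $(E_n)_*E_n$-comodules to $(E_t)_*E_t$-comodules which naturally sends $(E_n)_*Y$ to $(E_t)_*Y$ for every spectrum $Y$. It is restriction of quasicoherent sheaves to the locus of formal groups of height at most $t$.
\item Let $N$ be a $BP_*BP$-comodule whose local cohomology $H^j_{I_{t+1}}(N)$ vanishes for $j<\ell$. Then the map
\[\Ext^j_{BP_*BP}(BP_*,N)\to\Ext^j_{(E_t)_*E_t}\left((E_t)_*,(E_t)_*\otimes_{BP_*}N\right)\]
is an isomorphism for $j<\ell-1$.
\end{enumerate}
\end{theorem}

Part (2) is the low-degree range of the change-of-rings spectral sequence in \cite{HSlocal}, where the derived functors of the localization of comodules at $E(t)$ are identified with \v{C}ech cohomology at $I_{t+1}$.

\end{document}
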